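\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{{\cal A}}
\newcommand{\B}{{\cal B}}
\newcommand{\Lo}{{\cal L}}
\newcommand{\Zc}{{\cal Z}}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\PP}{{\bf P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\proof}{\noindent{\bf Proof.~}}
\newcommand{\qed}{~~\mbox{$\Box$}\medskip}

\title{Uniform bounds for the cohomology of local systems\\ on complements of line arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the first cohomology of a non-trivial rank one local system on the complement of a complex line arrangement has dimension at most an absolute constant, unless the local system comes from a single multiple point. Hence the Libgober--Yuzvinsky comparison with the Orlik--Solomon algebra holds for every such local system up to a bounded error, and is exact when the cohomology is large. If no line has trivial monodromy, the bound is 7, and it is 2 for real arrangements. In particular the Milnor fiber of $n$ non-concurrent lines has first Betti number at most $n+15$. The proofs combine an identity for Hermitian forms attached to the multiple points with the inequalities of Langer and Szemer\'edi--Trotter.
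\end{abstract}

\section{Introduction}

A basic problem about an arrangement $\A$ of lines in the complex projective plane is to determine what its intersection lattice says about $H^1(M,\Lo)$, where $M$ is the complement of $\A$ and $\Lo$ is a local system of rank one. These spaces depend only on $\pi_1(M)$. They govern the first Betti numbers of all finite abelian covers of $M$, the Milnor fiber among them. In this paper we show that, for non-trivial $\Lo$, they can be large for only one reason, and that this reason is visible in the lattice.

Our point of departure is the paper \cite{LY} of Libgober and Yuzvinsky. Let $A$ be the Orlik--Solomon algebra of $\A$. Identify $A_1$ with $\C^{\A}$, and for $a\in A_1$ with $\sum a_\ell=0$ let $\Lo(a)$ be the local system with monodromy $\exp(2\pi\sqrt{-1}\,a_\ell)$ around $\ell$. In \cite[Theorem 3.4]{LY} the cohomology $H^1(A,a)$ is computed from a matrix $Q=J^tJ-E$, where $J$ is an incidence matrix of points and lines and $E$ is the matrix of ones. The comparison theorem \cite[Theorem 5.3]{LY} states that
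\begin{equation}\label{LYeq}
\dim H^1(M,\Lo(a))=\sup_{N\in\Z^{\A}}\dim H^1(A,a+N)
\end{equation}
for all but finitely many cosets of those $a$ with $H^1(A,a)\ne0$. It gives no upper bound at the exceptional cosets, on the translated components of the characteristic varieties, or at their isolated points. The equality does fail for some local systems, see \cite{Su}.

The right hand side of (\ref{LYeq}) is now well understood. The components of the resonance variety correspond to multinets \cite{FY}, and those not coming from a single point have dimension at most 3 by \cite{PY,Yu}. Less is known about the left hand side. The available upper bounds involve the multiple points on one line \cite{CDO,XY} or resonance modulo a prime \cite{PS}, and we know of none that is independent of the arrangement. For the Milnor fiber, Papadima and Suciu \cite{PS} proved that the eigenvalues of order 3 have multiplicity at most 2, provided that no point has multiplicity $6,9,12,\dots$. Recently Xie, Yu and Zheng \cite{XYZ} proved that for non-concurrent lines all eigenvalues have order at most 5. Their theorem does not bound the multiplicities.

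Call the set of lines around which $\Lo$ has non-trivial monodromy the {\it support} of $\Lo$. If the support is concurrent, then $H^1(M,\Lo)$ is easily computed and (\ref{LYeq}) holds. Our main result (Theorem \ref{main}) is that there is an absolute constant $C$ such that
$$\dim H^1(M,\Lo)\le C$$
for every arrangement and every $\Lo$ whose support is not concurrent. If the support is all of $\A$, then
$$\dim H^1(M,\Lo)\le 7,$$
and 7 can be replaced by 2 when $\A$ is real.

It follows that the two sides of (\ref{LYeq}) differ by at most $C$ for {\it every} non-trivial local system, and that they agree whenever the left hand side exceeds $C$. It also follows that the characteristic varieties of depth greater than $C$ are determined by the lattice. For the Milnor fiber $F$ of $n$ non-concurrent lines we obtain
$$n-1\le b_1(F)\le n+15 .$$
We do not claim that these constants are optimal. We have not computed $C$, which inherits the very large constant of the complex Szemer\'edi--Trotter theorem; an example shows that $C\ge6$.

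The method is as follows. A holomorphic 1-form $\omega$ on a cyclic cover defines a class $\sqrt{-1}\,\omega\wedge\bar\omega$ which has square zero and is orthogonal to the lines. This observation, and the idea of combining it with an inequality of Hirzebruch type, come from \cite{XYZ}. We regard the coordinates of the class as Hermitian forms in $\omega$ and average their squares over a sphere, as in the proof of the Welch bounds \cite{W}. The result is a weighted version of the matrix $Q$ that detects the dimension of the cohomology (Theorem \ref{matrix}). Lines with trivial monodromy need a separate argument. Their contribution is controlled by the twisted intersection matrix of Artal Bartolo \cite{Ar}, whose corank we bound by counting incidences.

Section 2 contains the combinatorial estimates. In Section 3 we construct the Hermitian forms and treat characters of finite order with full support. In Section 4 we pass to arbitrary local systems and prove the main theorem. Section 5 is devoted to Milnor fibers and examples.

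\section{Collections of multiple points}

In this section $\B$ is a set of $n$ lines in $\PP^2=\PP^2(\C)$ that is not concurrent, i.e., no point lies on all of them. We denote by $P$ the set of points lying on at least two lines of $\B$, and by $m_p$ the number of lines of $\B$ through $p$. We call $\B$ {\it real} if its lines have real equations in some coordinates. Counting pairs of lines gives
\begin{equation}\label{pairs}
\sum_{p\in P}m_p(m_p-1)=n(n-1).
\end{equation}
We will use three known results.

\medskip
\noindent{\bf Theorem (L)} (\cite[Proposition 11.3.1]{La}, see also \cite{dZ}).
{\it If $m_p\le 2n/3$ for all $p$, then $\sum_{p\in P} m_p\ge n(n+3)/3$.}

\medskip
\noindent{\bf Theorem (S)} \cite{Sh}.
{\it Let $\B$ be real, with $m_p\le n-3$ for all $p$, and let $t_m$ be the number of points of multiplicity $m$. Then
$t_2+\frac32t_3\ge 8+\sum_{m\ge4}(2m-\frac{15}2)t_m$.}

\medskip
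\noindent{\bf Theorem (TZ)} \cite{T,Za}.
{\it For $j\ge2$, the number of lines containing at least $j$ out of $t$ given points of $\PP^2$ is $O(t^2/j^3+t/j)$, with an absolute implied constant.}

\medskip
Let us call a subset $R\subset P$ {\it heavy} if $m_p\ge3$ for all $p\in R$ and $\sum_{p\in R}m_p^2\ge n^2$. Parts (ii) and (iii) of the next lemma are implicit in \cite{XYZ}.

\begin{lemma}\label{heavy}
Suppose that $P$ has a heavy subset $R$. Then

(i) we have
\begin{equation}\label{langer}
\sum_{p\in P}m_p(m_p-2)\le\frac23\,n(n-3);
\end{equation}

(ii) $R$ contains a point of multiplicity at most 5;

(iii) if $\B$ is real, $R$ contains a point of multiplicity at most 4.
\end{lemma}

\proof
Fix $o\in P$ and put $n'=n-m_o\ge1$. For $p\in R\setminus\{o\}$ let $m'_p$ be the number of lines of $\B$ through $p$ that miss $o$. Then $m'_p\ge m_p-1\ge2$, whence $m_p^2\le\frac92m'_p(m'_p-1)$. Counting pairs of lines that miss $o$, we get
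$$n'(n'+2m_o)=n^2-m_o^2\le\sum_{p\in R\setminus\{o\}}m_p^2\le\frac92\,n'(n'-1).$$
Thus $m_o<\frac74n'$, that is, $m_o<\frac7{11}n$. So Theorem (L) applies, and subtracting its inequality from (\ref{pairs}) gives (i).

For $m\ge6$ we have $m^2\le\frac32m(m-2)$. If (ii) failed, (\ref{langer}) would therefore give $n^2\le n(n-3)$.

Suppose that (iii) fails. Then $5<\frac7{11}n$, so $n\ge 8$ and $m_p<\frac7{11}n<n-2$ for every $p$. By (\ref{pairs}) and Theorem (S),
$$n(n-1)\ge16+3t_3+\sum_{m\ge4}(m^2+3m-15)t_m\ge\sum_{m\ge5}m^2t_m\ge n^2,$$
which is absurd.\qed

Now we estimate how many further lines can meet $\B$ only at multiple points. For a line $\ell\notin\B$ put $k_\ell=|\ell\cap P|$.

\begin{proposition}\label{transversals}
There is an absolute constant $c$ with the following property. If $\Zc$ is a finite set of lines not in $\B$, each meeting the union of $\B$ only at points of $P$, then
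$$\sum_{\ell\in\Zc}\frac1{k_\ell}\le c .$$
\end{proposition}

\proof
Put $v_p=m_p/n$. Since $m_p^2\le2m_p(m_p-1)$, we have $\sum_{p\in P} v_p^2\le2$ by (\ref{pairs}). For $\ell\in\Zc$ we have $\sum_{p\in\ell\cap P}v_p=1$.

First consider the lines $\ell\in\Zc$ through a fixed $o\in P$, and put $n'=n-m_o\ge 1$. The multiplicities of the other points of $\ell\cap P$ add up to $n'$, so their squares add up to at least $n'^2/k_\ell$. These sets of points are disjoint for different $\ell$, and the lines of $\B$ through them miss $o$. Counting pairs of such lines gives $n'^2\sum_{\ell\ni o}1/k_\ell\le2n'(n'-1)$. So the lines through $o$ contribute at most 2 to the sum. At most 128 points have $v_p>1/8$, and we may discard all lines of $\Zc$ through them.

For $i\ge3$ put
$$P_i=\{p\in P\mid 2^{-i-1}<v_p\le2^{-i}\},\qquad \tau_i=4^{-i}|P_i|.$$
Then $\sum\tau_i\le4\sum v_p^2\le8$. For a remaining line $\ell$ put $j_i=j_i(\ell)=|\ell\cap P_i|$. We have $j_i<2^{i+1}$ and $\sum_i2^{-i}j_i\ge1$. The indices with $j_i=1$ contribute at most $1/4$ to the last sum, and so do the indices with $2^i>4k_\ell$. Let $I$ be the set of $i$ with $j_i\ge2$ and $2^i\le4k_\ell$. By H\"older's inequality,
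$$\frac12\le\sum_{i\in I}2^{-i}j_i\le\Big(\sum_{i\in I}2^{-5i}j_i^4\Big)^{1/4}\Big(\sum_{i\in I}2^{i/3}\Big)^{3/4}.$$
The last factor is $O(k_\ell^{1/4})$. Hence
$$\frac1{k_\ell}=O\Big(\sum_{i:\ j_i(\ell)\ge2}2^{-5i}j_i(\ell)^4\Big).$$
Fix $i$ and group the lines according to the integer $s$ with $2^s\le j_i(\ell)<2^{s+1}$. Theorem (TZ) gives
$$\sum_{\ell:\ j_i(\ell)\ge2}j_i(\ell)^4=O\Big(\sum_{s=1}^i\big(2^s|P_i|^2+2^{3s}|P_i|\big)\Big)=O\big(2^{5i}(\tau_i^2+\tau_i)\big).$$
Since $\sum_i(\tau_i^2+\tau_i)\le72$, the result follows.\qed

\section{Hermitian forms on $H^1(U,\Lo)$}

In this section $\B=\{\ell_1,\dots,\ell_n\}$ is as above and $U$ is its complement. We fix a local system $\Lo$ on $U$ of finite order $q$, with monodromy $\exp(2\pi\sqrt{-1}\,\alpha_i)$ around $\ell_i$, where $0<\alpha_i<1$ for every $i$. For $p\in P$ put $\alpha_p=\sum_{\ell_i\ni p}\alpha_i$. The point $p$ is called {\it resonant} if the product of the monodromies around the lines through it is 1, i.e., if $\alpha_p\in\Z$.

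Let $X$ be the blow up of $\PP^2$ at all points of $P$. Denote by $E_p$ the exceptional curves, by $H$ the pull back of the class of a line, and by $\tilde\ell$ the strict transform of a line $\ell$. Choose linear forms $f_i$ defining $\ell_i$ and one more linear form $f_0$. Let $\pi:Y\to X$ be the normalization of $X$ in the field obtained by adjoining $y$ with
$$y^q=\prod_{i=1}^n(f_i/f_0)^{q\alpha_i}.$$
This is a cyclic cover with group $G=\mu_q$, unramified over $U$ because $\sum\alpha_i\in\Z$. Let $\chi$ be the faithful character by which $G$ acts on $y$.

The branch divisor has normal crossings, so $Y$ has only cyclic quotient singularities. The exceptional fibers of its minimal resolution $\tilde Y$ are chains of rational curves, whence $H^1(Y,\C)=H^1(\tilde Y,\C)$. Let $V$ be the $\chi$-eigenspace of this space and write
$$V=V^+\oplus V^-,\qquad V^+\subset H^{1,0}(\tilde Y),\quad V^-\subset H^{0,1}(\tilde Y).$$
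Replacing $\Lo$ by its complex conjugate interchanges $V^+$ and $V^-$, up to conjugation. The following lemma is known (cf. \cite{Li,XYZ}).

\begin{lemma}\label{compact}
$\dim H^1(U,\Lo)=\dim V$.
\end{lemma}

\proof
Put $Y_0=\pi^{-1}(U)$. The $\chi$-eigenspace of $H^1(Y_0,\C)$ has dimension $\dim H^1(U,\Lo)$. Consider the Gysin sequence
$$0\to H^1(\tilde Y,\C)\to H^1(Y_0,\C)\to\bigoplus_D\C\to H^2(\tilde Y,\C),$$
where $D$ runs over the components of $\tilde Y\setminus Y_0$. We must show that the residues of a $\chi$-eigenvector $u$ vanish.

If $D$ is stable under some $g\ne1$, then $u$ and $g^*u=\chi(g)u$ have the same residue along $D$, so this residue is 0. A component dominating $\tilde\ell_i$ is fixed by the inertia group of $\ell_i$, which is non-trivial. The stabilizer of a component dominating $E_p$ is the image in $G$ of the local fundamental group of $U$ at $p$, so it is non-trivial as well. The remaining components are exceptional for $\tilde Y\to Y$. Their intersection matrix is negative definite, so their classes are linearly independent, and the residues along them vanish by exactness.\qed

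For $u,v\in V$ the class $u\cup\bar v\in H^2(Y,\C)$ is $G$-invariant. Hence there is a unique $\nu(u,v)\in H^2(X,\C)$ such that
$$\pi^*\nu(u,v)=\sqrt{-1}\;u\cup\bar v .$$
We define Hermitian forms on $V$ by $\Phi(u,v)=\nu(u,v)\cdot H$ and $\Phi_p(u,v)=\nu(u,v)\cdot E_p$, so that
$$\nu=\Phi\,H-\sum_{p\in P}\Phi_p\,E_p .$$
We abbreviate $\nu(u,u)$ to $\nu(u)$, and similarly for $\Phi$ and $\Phi_p$.

\begin{lemma}\label{forms}
(i) On $V^+$ the form $\Phi$ is positive definite and each $\Phi_p$ is positive semidefinite. The same holds for $-\Phi$ and $-\Phi_p$ on $V^-$.

(ii) If $p$ is not resonant, then $\Phi_p=0$. If $p$ is resonant, the rank of $\Phi_p$ is at most $m_p-\alpha_p-1$ on $V^+$ and at most $\alpha_p-1$ on $V^-$. In either case the two ranks add up to at most $m_p-2$.

(iii) For every $i$ we have $\sum_{p\in\ell_i}\Phi_p=\Phi$.

(iv) For every $u\in V$ we have $\nu(u)^2=0$, that is, $\sum_{p\in P}\Phi_p(u)^2=\Phi(u)^2$.

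(v) If $u\in V^+$ and $v\in V^-$, then $\nu(u,v)=0$.
\end{lemma}

\proof
Let $\Gamma\subset X$ be an irreducible curve and let $D$ be the normalization of any component of $\pi^{-1}(\Gamma)$. Then
\begin{equation}\label{curve}
\deg(D\to\Gamma)\;\nu(u,v)\cdot\Gamma=\sqrt{-1}\int_Du\wedge\bar v .
\end{equation}
This gives the semidefiniteness in (i). A non-zero holomorphic 1-form is non-zero on the preimage of a general line, so $\Phi$ is definite on $V^+$, and likewise on $V^-$.

If the inertia group of $\Gamma$ is non-trivial, it acts trivially on $D$ and non-trivially on $V$ through $\chi$. Then $V$ restricts to zero on $D$, and $\nu\cdot\Gamma=0$. For $\Gamma=\tilde\ell_i$, whose class is $H-\sum_{p\in\ell_i}E_p$, we obtain (iii). For $\Gamma=E_p$ with $p$ not resonant we obtain the first claim of (ii).

Let $p$ be resonant. Then $D\to E_p$ is a cyclic cover branched at the $m_p$ points $x_i=E_p\cap\tilde\ell_i$, which we take to be finite in a coordinate $x$. The restrictions to $D$ of the elements of $V^+$ have the form
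$$g(x)\prod_{\ell_i\ni p}(x-x_i)^{\alpha_i-1}\,dx$$
with $g$ rational. Holomorphy over finite points forces $g$ to be a polynomial, and holomorphy over infinity forces $\deg g\le m_p-\alpha_p-2$. By (\ref{curve}) this bounds the rank on $V^+$. Replacing each $\alpha_i$ by $1-\alpha_i$ gives the bound on $V^-$.

Statement (iv) holds because $u\cup u=0$ and $\pi^*$ is injective. In (v) the class $u\cup\bar v$ has type $(2,0)$ on $\tilde Y$. It is pulled back from $H^2(X,\C)$, which has type $(1,1)$ and injects into $H^2(\tilde Y,\C)$. Hence $\nu(u,v)=0$.\qed

We can now prove the central inequality. Let $J$ be the incidence matrix with rows indexed by $P$ and columns by $\B$, and let $E$ be the $n\times n$ matrix of ones.

\begin{theorem}\label{matrix}
Let $W$ be a subspace of $V^+$ or of $V^-$, of dimension $h\ge1$. Let $r_p$ be the rank of $\Phi_p$ on $W$, and let $\Delta$ be the diagonal matrix with entries $r_p/(r_p+1)$. Then the matrix
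$$Q_W=J^t\Delta J-\frac h{h+1}\,E$$
is positive semidefinite. In particular
\begin{equation}\label{key}
\frac h{h+1}\,n^2\le\sum_{p\in P}\frac{r_p}{r_p+1}\,m_p^2 .
\end{equation}
\end{theorem}

\proof
Changing the signs of all the forms if necessary, we may assume that $\Phi$ is positive definite on $W$. Use it to view each $\Phi_p$ as a positive semidefinite operator on $W$, and put $s_p=\tr\Phi_p$.

Over the unit sphere of $\C^h$, the mean of $|z_i|^4$ is $2/(h(h+1))$, and the mean of $|z_i|^2|z_j|^2$ is $1/(h(h+1))$ for $i\ne j$. Diagonalizing $\Phi_p$, we see that the mean of $\Phi_p(u)^2$ over the unit sphere of $W$ is $(s_p^2+\tr\Phi_p^2)/(h(h+1))$. So Lemma \ref{forms}(iv) gives
$$\sum_{p\in P}\big(s_p^2+\tr\Phi_p^2\big)=h(h+1).$$
If $r_p>0$, then $\tr\Phi_p^2\ge s_p^2/r_p$. Therefore
\begin{equation}\label{moment}
\sum_{r_p>0}\frac{r_p+1}{r_p}\,s_p^2\le h(h+1).
\end{equation}
On the other hand, taking traces in Lemma \ref{forms}(iii) gives $\sum_{p\in\ell_i}s_p=h$ for every $i$. Let $x\in\R^n$ and put $x_p=\sum_{\ell_i\ni p}x_i$. By the Cauchy--Schwarz inequality and (\ref{moment}),
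$$h^2\Big(\sum_ix_i\Big)^2=\Big(\sum_{r_p>0}s_px_p\Big)^2\le h(h+1)\sum_{p\in P}\frac{r_p}{r_p+1}\,x_p^2 .$$
This says that $x^tQ_Wx\ge0$. The choice $x=(1,\dots,1)$ gives (\ref{key}).\qed

For $h=1$, the matrix $2Q_W$ is the matrix $Q$ of \cite{LY} for the collection of points with $r_p=1$. When all $\alpha_i$ are equal, this case of the theorem gives the criterion of \cite{XYZ}. We record the following consequence of it and of Lemma \ref{forms}(ii).

\begin{corollary}\label{isheavy}
For every non-zero $u\in V^+\cup V^-$, the set of $p$ with $\Phi_p(u)\ne0$ is heavy and consists of resonant points. In particular (\ref{langer}) holds if $V\ne0$.
\end{corollary}

In two situations one can say more. The first is a numerical form of the Castelnuovo--de Franchis argument.

\begin{proposition}\label{scalar}
Put $d=\dim V$ and assume $d>0$. Suppose that both $V^+$ and $V^-$ are non-zero, or that $\B$ is real. Then the resonant points of multiplicity at least $d+2$ form a heavy set.
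\end{proposition}

\proof
For non-zero $u\in V^+\cup V^-$ put $w(u)=(\Phi_p(u)/\Phi(u))_{p\in P}$. By Lemma \ref{forms}(iv) this is a unit vector of $\R^P$. If $u$ and $v$ are two such elements and $\nu(u+v)=\nu(u)+\nu(v)$, then
$$0=\nu(u+v)^2=2\,\nu(u)\cdot\nu(v)=2\,\Phi(u)\Phi(v)\big(1-\langle w(u),w(v)\rangle\big),$$
whence $w(u)=w(v)$.

We claim that there are numbers $w_p$ such that $\Phi_p=w_p\Phi$ on both $V^+$ and $V^-$. If both spaces are non-zero, this follows from the previous paragraph and Lemma \ref{forms}(v).

Otherwise $\B$ is real, and we may assume that $V=V^+$. Take all the $f_i$ real. Complex conjugation lifts to an antiholomorphic involution $\sigma$ of $X$, $Y$ and $\tilde Y$, with $y\circ\sigma=\bar y$ and $\sigma g\sigma=g^{-1}$ for $g\in G$. Thus $u\mapsto\overline{\sigma^*u}$ is an antilinear involution of $V^+$. Let $V_0$ be its fixed space, a real form of $V^+$. For $u,v\in V_0$ we have
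$$\sigma^*(u\cup\bar v)=\bar u\cup v=-\,v\cup\bar u .$$
All points of $P$ are real, so $\sigma^*=-1$ on $H^2(X,\C)$. Hence $\nu(u,v)=\nu(v,u)$. It follows that $\nu(u+\sqrt{-1}\,v)=\nu(u)+\nu(\sqrt{-1}\,v)$, and so $w$ is constant on $V_0\setminus\{0\}$. The forms $\Phi$ and $\Phi_p$ are real and symmetric on $V_0$, so the claim follows by polarization.

If $w_p\ne0$, then the ranks of $\Phi_p$ on $V^+$ and $V^-$ add up to $d$. By Lemma \ref{forms}(ii), $p$ is resonant and $m_p\ge d+2$. These points form a heavy set by Corollary \ref{isheavy}.\qed

\begin{theorem}\label{seven}
Put $d=\dim H^1(U,\Lo)$. Then

(i) $d\le\max\{3,\ 8(n-2)/(n+16)\}$, and in particular $d\le7$;

(ii) if $\B$ is real, then $d\le2$;

(iii) if no resonant point has multiplicity greater than 3, then $d\le2$.
\end{theorem}

\proof
By Lemma \ref{compact} we have $d=\dim V$, and we may assume $d>0$. Part (ii) follows from Proposition \ref{scalar} and Lemma \ref{heavy}(iii).

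Suppose that both $V^+$ and $V^-$ are non-zero. Then $2\le d\le3$ by Proposition \ref{scalar} and Lemma \ref{heavy}(ii). Moreover some resonant point has multiplicity at least 4, so this case does not occur in (iii).

Otherwise we apply (\ref{key}) to $W=V$, using $r_p\le m_p-2$. The inequality $(m-4)^2\ge0$ can be rewritten, for $m\ge 2$, as
$$\frac{m-2}{m-1}\,m^2\le\frac49\,m(m-1)+\frac23\,m(m-2).$$
Summing over $P$ and using (\ref{pairs}) and (\ref{langer}), we obtain
$$\frac d{d+1}\,n^2\le\frac49\,n(n-1)+\frac49\,n(n-3)=\frac89\,n(n-2).$$
Thus $d(n+16)\le8(n-2)$, which proves (i).

In the situation of (iii), only triple points contribute to (\ref{key}), and each contributes at most $9/2$. There are fewer than $n^2/6$ of them. So $d/(d+1)<3/4$ and $d\le2$.\qed

\section{Characteristic varieties}

Now let $\A$ be an arbitrary arrangement of lines with complement $M$, and let $\Lo$ be a non-trivial rank one local system on $M$ with support $\B\subset\A$. The product of all the monodromies is 1, so $|\B|\ge2$. Multiplicities and resonance refer to $\B$, as before. We write $\A_p$ for the set of lines of $\A$ through $p$, and put
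$$\Sigma^k(M)=\{\Lo\mid\dim H^1(M,\Lo)\ge k\}.$$
We begin with two standard reductions.

\begin{lemma}\label{local}
If all lines of $\B$ pass through $p$, then $\dim H^1(M,\Lo)=|\A_p|-2$.
\end{lemma}

\proof
The local system $\Lo$ extends to the complement $M_0$ of $\A_p$, which is a $\C$-bundle over $\PP^1$ minus $|\A_p|$ points. Since $\Lo$ is non-trivial, the Euler characteristic gives $\dim H^1(M_0,\Lo)=|\A_p|-2$. Every other line of $\A$ meets the lines of $\B$ at distinct points, so $\Lo$ is non-trivial on it. By the Gysin sequence, removing these lines does not change $H^1$.\qed

\begin{lemma}\label{torsion}
There is a local system $\Lo'$ of finite order with support $\B$ such that $\dim H^1(M,\Lo')\ge\dim H^1(M,\Lo)$ and every point resonant for $\Lo'$ is resonant for $\Lo$.
\end{lemma}

\proof
Put $k=\dim H^1(M,\Lo)$. By \cite{BW}, $\Sigma^k(M)$ is a finite union of translates of subtori by points of finite order. The same is then true of its intersection with the torus of characters that are trivial around the lines outside $\B$. Take a component of this intersection containing $\Lo$. The conditions on the support and on the resonant points define a non-empty Zariski open subset of it, and the points of finite order are dense.\qed

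Assume next that $\B$ is not concurrent and that $\Lo$ has finite order, and use the notation of Section 3. Let $\Zc$ be the set of lines of $\A\setminus\B$ that meet the union of $\B$ only at resonant points of $P$. Note that $k_\ell\ge2$ for $\ell\in\Zc$. The matrix in the following proof is that of \cite{Ar}; see also \cite[Section 3]{AFG}.

\begin{proposition}\label{unramified}
We have
$$\dim H^1(M,\Lo)\le\dim H^1(U,\Lo)+\Big(\sum_{\ell\in\Zc}\frac1{k_\ell-1}\Big)^2 .$$
\end{proposition}

\proof
Let $U'$ be obtained from $X$ by removing the curves $\tilde\ell_i$, for $\ell_i\in\B$, and the curves $E_p$, for $p$ not resonant. Then $\Lo$ extends to $U'$ and has non-trivial monodromy around each removed curve. Since $\pi_1(U)\to\pi_1(U')$ is onto, $H^1(U',\Lo)$ injects into $H^1(U,\Lo)$.

The curve $U'\setminus M$ has smooth components $\Gamma$. Deleting its finitely many singular points from $U'$ does not affect cohomology in degrees at most 2. So there is a Gysin sequence
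$$0\to H^1(U',\Lo)\to H^1(M,\Lo)\to\bigoplus_\Gamma H^0(\Gamma,\Lo)\stackrel{\gamma}{\longrightarrow}H^2(U',\Lo).$$
Each $\Gamma$ is open in some $E_p$ with $p$ resonant, or in some $\tilde\ell$ with $\ell\in\A\setminus\B$. If the closure of $\Gamma$ meets a removed curve, it does so transversally at a point lying on no other removed curve, and then $H^0(\Gamma,\Lo)=0$. The remaining $\Gamma$ are the compact rational curves $\tilde\ell$ with $\ell\in\Zc$. On each of them choose a flat section of $\Lo$ of length one.

Compose $\gamma$ with the restriction to $\bigoplus_{\ell\in\Zc}H^2(\tilde\ell,\Lo)$. We obtain a square matrix $S$ indexed by $\Zc$, with $\ker\gamma\subset\ker S$. Its diagonal entries are the self-intersections $\tilde\ell^{\,2}=1-k_\ell$. An off-diagonal entry is 0 if the two curves are disjoint, and otherwise it is the ratio of the two sections at their common point. Thus $S$ is Hermitian and its off-diagonal entries have modulus at most 1.

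Let $\Lambda$ be the diagonal matrix with entries $(k_\ell-1)^{-1/2}$ and put $K=\Lambda S\Lambda+{\rm Id}$. Then $K$ is Hermitian with zero diagonal, and $\dim\ker S$ is the multiplicity of its eigenvalue 1. Therefore
$$\dim\ker S\le\tr K^2\le\sum_{\ell\ne\ell'}\frac1{(k_\ell-1)(k_{\ell'}-1)},$$
and the result follows.\qed

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $\A$ be any arrangement of lines in $\PP^2(\C)$, and let $\Lo$ be any rank one complex local system on its complement $M$ whose support $\B$ is not concurrent. Then
$$\dim H^1(M,\Lo)\le C .$$
Suppose moreover that every line of $\A\setminus\B$ contains a point lying on exactly one line of $\B$ (for instance, that $\B=\A$). Then
$$\dim H^1(M,\Lo)\le7 ,$$
and $\dim H^1(M,\Lo)\le2$ if in addition $\B$ is real or has no resonant point of multiplicity greater than 3.
\end{theorem}

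\proof
By Lemma \ref{torsion} we may assume that $\Lo$ has finite order. Since $k_\ell-1\ge k_\ell/2$ for $\ell\in\Zc$, Proposition \ref{unramified}, Theorem \ref{seven} and Proposition \ref{transversals} give the first statement with $C=7+4c^2$. Under the extra hypothesis $\Zc$ is empty, and the other statements follow from Proposition \ref{unramified} and Theorem \ref{seven}.\qed

\begin{corollary}\label{comparison}
For every $a\in A_1$ with $\sum a_\ell=0$ and $a\notin\Z^{\A}$ we have
$$0\le\dim H^1(M,\Lo(a))-\sup_{N\in\Z^{\A}}\dim H^1(A,a+N)\le C .$$
The difference is 0 whenever $\dim H^1(M,\Lo(a))>C$. If no $a_\ell$ is an integer, both statements hold with 7 in place of $C$.
\end{corollary}

\proof
The first inequality is \cite[Corollary 4.3]{LY}. By Theorem \ref{main}, it remains to show that the difference is 0 when the support is concurrent at a point $p$. Choose $N$ so that $a'=a+N$ has coordinate sum 0 and vanishes outside $\A_p$. By \cite[Lemma 3.1]{LY}, $a'x=0$ for every $x\in A_1$ with these two properties. Hence $\dim H^1(A,a')\ge|\A_p|-2$, and Lemma \ref{local} completes the proof.\qed

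\begin{corollary}\label{deep}
Let $T_p$ be the torus of characters that are trivial around the lines not in $\A_p$. For $k>C$ we have
$$\Sigma^k(M)\setminus\{1\}=\bigcup_{|\A_p|\ge k+2}T_p\setminus\{1\}.$$
In particular, these characteristic varieties are determined by the intersection lattice, and they have no translated components and no isolated points other than 1.
\end{corollary}

\proof
Combine Lemma \ref{local} and Theorem \ref{main}.\qed

\begin{remark}
{\rm A generic plane section preserves the fundamental group of the complement and the flats of codimension 2. So the results of this section and the next hold for hyperplane arrangements in any dimension, with ``concurrent'' meaning ``containing a common flat of codimension 2''.}
\end{remark}

\section{Milnor fibers and examples}

\noindent{\bf 5.1. Milnor fibers.}

\medskip
\noindent Let $\A$ consist of $n$ non-concurrent lines $f_i=0$, and let $F=\{\prod f_i=1\}\subset\C^3$ be its Milnor fiber. For $q>1$ let $e_q$ be the multiplicity of a primitive $q$-th root of unity $\lambda$ as an eigenvalue of the monodromy on $H^1(F,\C)$. It does not depend on the choice of $\lambda$, and it vanishes unless $q$ divides $n$. In that case $e_q=\dim H^1(M,\Lo)$, where $\Lo$ has monodromy $\lambda$ around every line \cite{CS}. With $\varphi$ denoting Euler's function,
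$$b_1(F)=n-1+\sum_{q>1}\varphi(q)\,e_q .$$
By \cite{XYZ}, $e_q=0$ for $q\ge6$, and also $e_5=0$ if $\A$ is real. We bound the remaining terms.

\begin{theorem}\label{milnor}
(i) We have $e_2\in\{0,2\}$, $e_3\le4$, $e_4\le7$ and $e_5\le3$.

(ii) If $q$ and $q'$ are coprime, then $e_q=0$ or $e_{q'}=0$.

(iii) We have $b_1(F)\le n+15$.

(iv) If $\A$ is real, then $e_3\le1$, $e_4\le2$ and $b_1(F)\le n+5$.
\end{theorem}

\proof
We apply Section 3 with $\B=\A$. The resonant points are those with $q\mid m_p$. If $e_q\ne0$, then by Corollary \ref{isheavy} the set $R_q=\{p\mid m_p\ge3,\ q\mid m_p\}$ is heavy and (\ref{langer}) holds. (With Lemma \ref{heavy} this recovers the vanishing quoted above.) Recall from the proof of Theorem \ref{seven} that $\dim V\le3$ if both $V^+$ and $V^-$ are non-zero.

(i) For $q=2$, complex conjugation interchanges $V^+$ and $V^-$, so $e_2$ is even and at most 3. The bound for $e_4$ is Theorem \ref{seven}(i).

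Suppose $e_3\ge5$. Then $V$ equals $V^+$ or $V^-$, and we apply (\ref{key}) with $h=5$. By Lemma \ref{forms}(ii), $r_p\le1$ if $m_p=3$ and $r_p\le3$ if $m_p=6$. At all other resonant points $m_p\ge9$ and $r_p\le5$. In every case
$$\frac{r_p}{r_p+1}\,m_p^2\le\frac12\,m_p(m_p-1)+\frac12\,m_p(m_p-2).$$
By (\ref{pairs}) and (\ref{langer}), the right hand sides add up to less than $\frac56n^2$. This contradicts (\ref{key}).

Suppose $e_5\ge4$, and take all $\alpha_i=2/5$. Again $V$ equals $V^+$ or $V^-$, and we apply (\ref{key}) with $h=4$. If $m_p=5$, then $\alpha_p=2$ and $r_p\le2$. At all other resonant points $m_p\ge10$ and $r_p\le4$. In every case
$$\frac{r_p}{r_p+1}\,m_p^2\le\frac65\,m_p(m_p-2).$$
By (\ref{langer}), the right hand sides add up to less than $\frac45n^2$, again a contradiction.

(ii) Suppose that $R_q$ and $R_{q'}$ are both heavy. A point lying in both has $m_p\ge6$. Since $m^2\le3m(m-2)$ for $m\ge3$ and $2m^2\le3m(m-2)$ for $m\ge6$, we get
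$$2n^2\le\sum_{p\in R_q}m_p^2+\sum_{p\in R_{q'}}m_p^2\le3\sum_{p\in P}m_p(m_p-2)\le2n(n-3),$$
which is impossible.

(iii) By (i) and (ii), $b_1(F)-(n-1)=\max\{e_2+2e_4,\ 2e_3,\ 4e_5\}\le16$.

(iv) If $e_3\ge2$, Proposition \ref{scalar} gives a heavy set of points whose multiplicities are at least 4 and divisible by 3. This contradicts Lemma \ref{heavy}(ii). The bound $e_4\le2$ is Theorem \ref{seven}(ii). Since $e_5=0$, the maximum in (iii) is at most 6.\qed

\medskip
\noindent{\bf 5.2. Examples.}

\medskip
1. {\it Equality in (\ref{key}).} Take all $\alpha_i=1/q$ and $W=V^+$. Equality holds for the three classical arrangements below, whose numbers $e_q$ are well known (see \cite{PS}).
\begin{center}
\begin{tabular}{lccclc}
 & $n$ & $q$ & $h$ & resonant points & both sides of (\ref{key})\\ \hline
braid & 6 & 3 & 1 & 4 triple, $r_p=1$ & 18\\
dual Hesse & 9 & 3 & 2 & 12 triple, $r_p=1$ & 54\\
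Hesse & 12 & 4 & 2 & 9 quadruple, $r_p=2$ & 96
\end{tabular}
\end{center}
The second row shows that Theorem \ref{seven}(iii) is sharp. We know of no local system with full non-concurrent support and $\dim H^1(M,\Lo)>2$.

\medskip
2. {\it The constant $C$ is at least 6.} Consider the icosidodecahedral arrangement of \cite{Yo}. It consists of the six lines $\B$ polar to the fivefold axes of an icosahedron and the ten lines polar to its threefold axes. The six lines are in general position, and each of the ten meets them in three of their fifteen nodes. Let $\Lo$ have monodromy $-1$ around the lines of $\B$ and 1 around the others.

Here $Y$ is a K3 surface. The invariant part of $H^2(Y,\C)$ has dimension 16. The anti-invariant part therefore has dimension 6, and since it contains $H^{2,0}\oplus H^{0,2}$, its part of type $(1,1)$ has dimension 4. The strict transform of each of the ten lines misses the branch curve and splits into two curves $\ell^+$ and $\ell^-$. The ten classes $\ell^+-\ell^-$ thus satisfy at least six independent linear relations. By the Gysin sequence, each relation is the residue of an anti-invariant class in $H^1(\pi^{-1}(M),\C)$. Hence $\dim H^1(M,\Lo)\ge6$.

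As this arrangement is real, it also shows that the bound 2 in Theorem \ref{main} fails without the hypothesis on the lines of $\A\setminus\B$.

\end{document}
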